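\documentclass[a4paper,twoside,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Late coefficients of the Ising pressure]{The late coefficients and the essential singularity\\ of the pressure of the Ising model\\ at all subcritical temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Taylor coefficients $f_k$, at zero field, of the pressure of the Ising model on $\Z^d$, $d\ge2$, at any temperature below the critical one. Nemes obtained the late coefficients of Debye's expansions from a representation with a positive kernel. In the same spirit, we express $f_k$ through a positive mixture of exponentials indexed by the size of a droplet. We deduce that the $f_k$ eventually alternate in sign and that $|f_k|=k!^{1/(d-1)}(A+o(1))^k$, where $A$ is the constant predicted by the droplet theory of Andreev, Fisher and Langer. In particular, the pressure cannot be continued analytically through the phase transition. Isakov had proved the last statement at sufficiently low temperatures.
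\end{abstract}
\maketitle

\section{Introduction and main results}\label{s1}

Whether an isotherm can be continued analytically through a first-order phase transition is an old question of statistical mechanics. In the theory of van der Waals it can. In the 1960s, Andreev \cite{Andreev}, Fisher \cite{Fisher} and Langer \cite{Langer} argued that for short-range forces it cannot, because rare large droplets of the other phase create an essential singularity. Langer treated the critical droplet as a saddle point, and so predicted the late terms of the Taylor series at the transition (see also \cite{GNW}).

The standard test case is the nearest-neighbour Ising model, whose pressure is
\[
f(h)=\lim_{\Lambda\uparrow\Z^d}\frac1{|\Lambda|}\log\sum_{\sigma\in\{\pm1\}^\Lambda}\exp\Big(\beta\sum_{\{x,y\}\subset\Lambda,\ x\sim y}\sigma_x\sigma_y+h\sum_{x\in\Lambda}\sigma_x\Big).
\]
We fix $d\ge2$ and $\beta>\beta_c(d)$. The truncated two-point function of the plus state decays exponentially \cite{DGR}, and by the GHS inequality it does so uniformly in $h\ge0$. By the bounds of Lebowitz \cite{Lebowitz}, $f$ is therefore infinitely differentiable on $[0,\infty)$, and
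\begin{equation}\label{fk}
f_k:=\frac{f^{(k)}(0+)}{k!}=\frac1{k!}\sum_{x_2,\dots,x_k\in\Z^d}\langle\sigma_0;\sigma_{x_2};\dots;\sigma_{x_k}\rangle^+\qquad(k\ge1),
\end{equation}
where the summands are the joint cumulants in the plus state at $h=0$. The coefficient $f_1$ is the spontaneous magnetisation $m^*>0$. Let $\tau(\nu)$ be the surface tension in the direction $\nu$, normalised so that an interface of area $a$ has weight $e^{-\tau(\nu)a+o(a)}$. Put
\[
W=\{x\in\mathbb R^d: x\cdot\nu\le\tau(\nu)\text{ for all unit vectors }\nu\},\qquad w=d\,|W|^{1/d}.
\]
Then $W$ is the Wulff shape, and $w$ is the least surface energy of a set of unit volume. Droplet theory predicts that, up to a factor $e^{o(k)}$,
\begin{equation}\label{droplet}
f_k\approx\frac1{k!}\int_0^\infty(-2m^*V)^k\exp\big(-wV^{\frac{d-1}d}\big)\,dV .
\end{equation}

Kunz and Souillard \cite{KS} established the corresponding singularity in independent percolation, where the coefficients are exactly the moments of the cluster size. For the Ising model the coefficients are cumulants, and cancellations have to be excluded. Isakov \cite{Isakov} did this in 1984 for sufficiently large $\beta$. He bounded $|f_k|$ above and below by $k!^{1/(d-1)}$ times exponentials, whose rates agree asymptotically as $\beta\to\infty$. Friedli and Pfister \cite{FP} proved non-analyticity for two-phase Pirogov--Sinai models, again at low temperature. These arguments rest on convergent expansions in Peierls contours, which are not available near $\beta_c$. As far as we know, the existence of the singularity for all $\beta>\beta_c$ has remained open, even for $d=2$, and \eqref{droplet} has not been proved at any fixed temperature.

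Here we prove \eqref{droplet} for all $d\ge2$ and all $\beta>\beta_c$. We take our strategy from the work of Nemes \cite{Nemes} on the Hankel and Bessel functions, which builds on that of Berry and Howls \cite{BH}. There the coefficients are first written as moments of a kernel contributed by the adjacent saddles. The kernel is non-negative, so nothing cancels, and its leading asymptotics determine the late coefficients. In our problem the part of the adjacent saddle is played by a droplet of the minus phase, and the kernel is a probability distribution. As in \cite{Nemes}, an early coefficient, here $f_1$, reappears in the late ones.

Throughout, $c$ and $C$ denote positive constants which do not depend on $k$ and may change from line to line, and $[z^k]$ extracts a Taylor coefficient at the origin. We write
\[
L=k^{\frac1{d-1}},\qquad I(y)=w\Big(\frac y{2m^*}\Big)^{\frac{d-1}d}.
\]
The first theorem is the representation on which everything else depends.

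\begin{theorem}\label{thm1}
For every sufficiently large $k$ there are a positive integer $n\le k^6$, a bounded random variable $Y\ge0$, and a random function $\varepsilon(z)$, holomorphic for $|z|\le\log k$ and real for real $z$, such that
\begin{equation}\label{rep}
n^df_k=(-L)^k\,[z^k]\log\E\big(e^{kzY+\varepsilon(z)}\big)+O\big((\log k)^{Ck}\big).
\end{equation}
With $\|\varepsilon\|=\max_{|z|\le\log k}|\varepsilon(z)|$, they have the following properties.
\begin{enumerate}
\item[(i)] $\|\varepsilon\|\le kL^{-1/8}$. Both $Y$ and $\varepsilon$ vanish outside an event $\mathcal E$ with $\E(e^{2\|\varepsilon\|};\mathcal E)\le e^{-\log^2k}$.
\item[(ii)] $\PP(Y\ge y)\le k^Ce^{-ckI(y)}$ for all $y\ge0$.
\item[(iii)] If $y_0,\eta>0$ are fixed and $k$ is large, then
\[
\PP(Y\ge y)\le e^{-(1-\eta)kI(y)}\ \text{ for all }y\ge y_0,\qquad \PP(Y\ge y_0)\ge e^{-(1+\eta)kI(y_0)}.
\]
\end{enumerate}
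\end{theorem}

The quantity $\frac12L^dY$ will be the number of sites in large finite Fortuin--Kasteleyn clusters of negative spin. The second theorem is our main result.

\begin{theorem}\label{thm2}
Let $d\ge2$ and $\beta>\beta_c(d)$. Then $(-1)^kf_k>0$ for all sufficiently large $k$, and
\begin{equation}\label{main}
\lim_{k\to\infty}\bigg(\frac{|f_k|}{k!^{1/(d-1)}}\bigg)^{1/k}=A:=\frac{2m^*}{\big((d-1)^d\,|W|\big)^{1/(d-1)}} .
\end{equation}
In particular, $\sum f_kh^k$ diverges for every $h\ne0$, and the restriction of $f$ to $h>0$ has no analytic continuation to a neighbourhood of $h=0$.
\end{theorem}

By Stirling's formula, this is the prediction \eqref{droplet}. For $d=2$ the constant $A=2m^*/|W|$ is explicit, since $m^*=(1-\sinh^{-4}2\beta)^{1/8}$ and $W$ is the region $\cosh x_1+\cosh x_2\le\cosh^22\beta/\sinh2\beta$ (see \cite{RW}).

Several of our tools are borrowed. Ott \cite{Ott} used the noise of a Glauber dynamics to obtain cluster expansions outside the perturbative regime. The coupling estimate that we need is due to Martinelli and Olivieri \cite{MO} and, for random-cluster models, to Harel and Spinka \cite{HS}. The freezing of variables near ``dangerous'' sites goes back to Beck \cite{Beck}. The use of a separate saddle point for each droplet, in order to fix the sign of its contribution, is Isakov's.

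In Section \ref{s2} we construct $Y$ and $\varepsilon$ and prove \eqref{rep} and (i). Section \ref{s3} contains the bounds (ii) and (iii). Theorem \ref{thm2} is deduced in Section \ref{s4}, which uses only the statement of Theorem \ref{thm1}. Section \ref{s5} lists some remaining questions, and two auxiliary estimates are proved in the appendices.

\section{Proof of the representation}\label{s2}

\subsection{The random-cluster model}
Distances are measured in the maximum norm, and $\Lambda_r=[-r,r]^d\cap\Z^d$. ``Connected'' refers to nearest neighbours, and ``$*$-connected'' to points at distance $1$. Let $\phi^1_\Lambda$ and $\phi^0_\Lambda$ be the wired and free random-cluster measures with $q=2$ and $p=1-e^{-2\beta}$, and let $\phi=\lim\phi^1_\Lambda$. The plus state is obtained from $\phi$ by giving the spin $+1$ to infinite clusters and independent fair signs to finite ones. In the same way $\phi^1_\Lambda$ yields the Ising measure $\mu^+_\Lambda$ with plus boundary condition, and $m^*=\phi(0\leftrightarrow\infty)$. We use the comparison between boundary conditions and the finite energy property freely \cite{Grimmett}.

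For an integer $\ell$, the \emph{blocks} of side $\ell$ are $Q_u=\ell u+\{0,\dots,\ell-1\}^d$, $u\in\Z^d$. Let $Q'_u$ and $Q''_u$ be the concentric cubes of sides $5\ell$ and $9\ell$. We call $Q_u$ \emph{regular} if the configuration restricted to $Q_u'$ has exactly one cluster of diameter at least $\ell$, called its \emph{giant}, and this cluster meets every $Q_{u'}$ with $|u'-u|\le1$. The giants of two regular blocks at distance $1$ intersect. We rely on four known results, of which the first three hold for every $\beta>\beta_c$.

\begin{enumerate}
\item[(A)] If $E$ depends on the edges of $\Lambda_r$ and $E'$ on the edges not in $\Lambda_{2r}$, then
\[
|\phi(E\cap E')-\phi(E)\phi(E')|\le Ce^{-cr}\phi(E)\phi(E').
\]
See \cite{Alexander} for $d=2$ and \cite{DGR} for $d\ge3$. In particular, $\phi^0_{\Lambda_{2r}}(E)$ and $\phi^1_{\Lambda_{2r}}(E)$ are both equal to $(1+O(e^{-cr}))\phi(E)$.
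\item[(B)] $\phi(Q_u\text{ is not regular})\le Ce^{-c\ell}$. See \cite{CM} for $d=2$ and \cite{Pisztora,Bod05} for $d\ge3$.
\item[(C)] If $v>0$ is fixed and small enough, and $\Lambda$ is a cube of side $r\to\infty$, then
\[
\log\mu^+_\Lambda\Big(\sum_{x\in\Lambda}\sigma_x\le m^*(1-2v)r^d\Big)=-\big(wv^{\frac{d-1}d}+o(1)\big)r^{d-1}.
\]
See \cite{Ioffe1,Ioffe2} for $d=2$, and \cite{Bod99,CP} together with \cite{Bod05,Bod06} for $d\ge3$.
\item[(D)] Let $S\subset\Z^d$ be finite and connected, and let $H$ be a component of its complement. The edges joining $S$ to $H$ have a $*$-connected set of endpoints in $S$ and a $*$-connected set of endpoints in $H$. See \cite{Timar}.
\end{enumerate}

For finite $S\subset\Z^d$, let $\overline S$ be the complement of the unbounded component of $\Z^d\setminus S$. The sets $S$ and $\overline S$ have the same projections on the coordinate hyperplanes, so the Loomis--Whitney inequality gives
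\begin{equation}\label{LW}
|\overline S|\le|S|^{\frac d{d-1}} .
\end{equation}
Let $\mathcal C$ be a finite cluster of diameter at least $\ell$, and let $S$ index the blocks that it meets. Denote by $\Gamma(\mathcal C)$ the set of points of $S$ with a neighbour outside $\overline S$. If $\mathcal C$ meets a regular block, it contains the giant and so meets all neighbouring blocks. Together with (D), this shows that
\begin{equation}\label{Gamma}
\begin{gathered}
\Gamma(\mathcal C)\text{ is a $*$-connected set of at least }\ell^{-1}\diam\mathcal C\text{ irregular blocks},\\
\text{and the blocks of }\overline{\Gamma(\mathcal C)}\text{ cover }\mathcal C .
\end{gathered}
\end{equation}

\subsection{The plus state as a function of independent variables}
We take independent random variables, called the \emph{noise}. They are a fair sign for each vertex and, for each edge $e$ and integer $j\le0$, a time uniform in $(j-1,j)$ and a mark uniform in $(0,1)$.

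The heat-bath dynamics in a finite box updates $e$ at each of its times. If the endpoints of $e$ are joined without using $e$ (possibly through a wired boundary), then $e$ becomes open if and only if the mark is at most $p$. Otherwise the threshold is $p/(2-p)$. The \emph{upper} dynamics has wired boundary and starts with all edges open. The \emph{lower} dynamics has free boundary and starts with all edges closed. By monotonicity, any dynamics in a larger box that starts earlier lies between these two.

As the box increases to $\Z^d$ and the starting time tends to $-\infty$, the upper dynamics decreases to a limit $\omega(t)$, $t\le0$. Conditionally on the update times, each $\omega(t)$ has law $\phi$. Put $\omega=\omega(0)$. Give each finite cluster of $\omega$ the sign of its lexicographically first vertex, and each infinite cluster the sign $+1$. The resulting field $\sigma$ is distributed as the plus state.

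From now on,
\[
\ell=\lceil\log^6k\rceil .
\]
A \emph{site} is a point $v=(u,j)\in\Z^d\times\Z_{\le0}$, and the sites $(u,0)$ form the \emph{top layer}. The \emph{cell} of $v$ consists of the edges whose first endpoint is in $Q_u$, during the times $((j-1)\ell,j\ell]$. Let $X_v$ be the noise of this cell, including the signs in $Q_u$ if $j=0$.

We call $v$ \emph{good} if the upper and lower dynamics in $Q_u''$, started at time $(j-2)\ell$, agree on $Q_u'$ and make $Q_u$ regular at all times in $[(j-1)\ell,j\ell]$. Otherwise $v$ is \emph{bad}. This depends only on the noise in $\mathcal V(v)=\{v':|v'-v|\le4\}$. We show in Appendix \ref{appA} that
\begin{equation}\label{bad}
\PP(v\text{ is bad})\le Ce^{-c\sqrt\ell}\le Ce^{-c\log^3k}.
\end{equation}
We join bad sites at distance at most $10$, and call the resulting classes \emph{bad components}. The next lemma is deterministic.

\begin{lemma}\label{local}
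Let $K$ be a finite bad component. On the cells of $K$, the process $\omega(t)$ is determined by $K$ and the $X_v$ with $\dist(v,K)\le20$. It coincides there with the upper dynamics in any space-time box containing the cells of these $v$.
\end{lemma}

\begin{proof}
Consider the upper dynamics in such a box. Every site $v=(u,j)\notin K$ within distance $10$ of $K$ is good. Hence the configuration on $Q'_u$ during the corresponding time interval is a fixed function of the noise in $\mathcal V(v)$. We treat the updates in the cells of $K$ in chronological order.

Suppose that $e$ is updated in the cell of $(u,j)\in K$. Let $K_j=\{u':(u',j)\in K\}$, and let $S$ be the component of $\{u':\dist(u',K_j)\le3\}$ that contains $u$. Let $H$ be a component of $\Z^d\setminus S$. The blocks $Q_{u'}$ of $H$ adjacent to $S$ are at distance $4$ from $K_j$. They are therefore regular, and their cubes $Q'_{u'}$ do not contain $e$. By (D), their giants are all joined within these cubes.

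Now take an open path that joins the endpoints of $e$ and avoids $e$. Each of its excursions from the blocks of $S$ stays in a single $H$; the wired boundary lies in the unbounded one. If an excursion goes farther than $\ell$ from the blocks of $S$, then its first and last vertices belong to the giants just described, and it can be rerouted through them. The update is thus decided by the current configuration on the blocks within distance $6$ of $K_j$, which is known by induction.
\end{proof}

We need two local approximations of $\sigma$. For $x\in Q_u$, run the upper dynamics in $Q_u''$ from time $-2\ell$ to time $0$. Let $\sigma^0_x$ be the sign of the resulting cluster of $x$ if its diameter is less than $\ell$, and $+1$ otherwise. If $(u,0)$ is good, then
\begin{equation}\label{sigma0}
\sigma_x=\sigma_x^0-2\cdot\mathbf 1\{x\text{ lies in a finite cluster of diameter}\ge\ell\text{ and sign }-1\}.
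\end{equation}
In particular, $\E\sigma^0_x=m^*+o(1)$ uniformly in $x$.

Next, for large $r$, run the upper dynamics in $x+\Lambda_{r\ell}$ from time $-r\ell$. Let $\sigma_x^{(r)}$ be the sign of the resulting cluster of $x$ if its diameter is at most $r\ell/2$, and $+1$ otherwise. By Lemma \ref{local} and \eqref{Gamma}, $\sigma^{(r)}_x=\sigma_x$ unless, for some $j\ge r/100$, a bad component with at least $j$ sites meets the top layer within distance $100j$ of the block of $x$. We count connected sets and use \eqref{bad} and the finite range of dependence. This gives
\begin{equation}\label{approx}
\PP(\sigma_x^{(r)}\ne\sigma_x)\le Ce^{-cr}.
\end{equation}

\subsection{Reduction to a finite volume}\label{torus}
Put $n=k^5\ell$. In the \emph{periodic model}, the noise is independent within one period and is repeated with period $n$ in each spatial direction. Simultaneous updates are performed in lexicographic order. All the above definitions make sense and produce periodic fields, and the deterministic statements remain true. Let
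\[
M=\sum_{x\in(\Z/n\Z)^d}\sigma_x,\qquad \T=(\Z/k^5\Z)^d\times\{-k^4,\dots,0\},
\]
and let $B$ be the set of bad sites of $\T$. By \eqref{bad},
\begin{equation}\label{manybad}
\PP(|B|\ge j)\le e^{-cj\log^3k}\qquad(j\ge1).
\end{equation}
If $|B|\le k$, then each bad component meeting the top layer has at most $k$ sites, and so $\sigma^{(k^3)}=\sigma$.

Let $\kappa_k$ denote the $k$th cumulant. We claim that
\begin{equation}\label{cum}
k!\,f_k=n^{-d}\kappa_k(M)+o(1).
\end{equation}
By the formula for cumulants in terms of moments, a joint cumulant of $k$ variables bounded by $1$ changes by at most $Ck^{2k}\delta$ if each variable is altered with probability at most $\delta$. It vanishes if the variables split into two independent groups.

A set of $k$ points of diameter $D$ splits into two groups at distance at least $D/k$. By \eqref{approx} with $r=\lfloor D/(3k\ell)\rfloor$, the terms of \eqref{fk} of diameter greater than $n$ have a total of at most
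\[
\sum_{D>n}(2D+1)^{dk}\,Ck^{2k}e^{-cD/(k\ell)}=o(1).
\]
In the other terms we replace $\sigma$ by $\sigma^{(k^3)}$. We do the same in the expression of $n^{-d}\kappa_k(M)$ as a sum of joint cumulants with one point at the origin. By \eqref{approx} and \eqref{manybad}, the total error is at most $e^{Ck\log k-ck\log^3k}$. After the replacement, only sets of diameter at most $3k^4\ell$ contribute, and for these the two models have the same law. This proves \eqref{cum}.

\subsection{Conditioning on the droplets}
We continue in the periodic model. For a set $U$ of sites, let $\PP_U$ be the product measure in which the variables $X_v$, $v\in U$, are frozen at their actual values and the others are resampled. Fix a small $\delta>0$, depending only on $d$. Call $v$ \emph{dangerous} if $\PP_U(v\text{ is bad})>\delta$ for some $U\subset\mathcal V(v)$. Bad sites are dangerous, and being dangerous depends only on the noise in $\mathcal V(v)$. By Markov's inequality and \eqref{bad},
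\begin{equation}\label{danger}
\PP(j\text{ given sites are all dangerous})\le e^{-cj\log^3k}.
\end{equation}

Suppose that $|B|\le k$. Let $F\subset(\Z/k^5\Z)^d$ be the union of the sets $\overline S$, where $S$ runs over the $*$-components of $\{u:(u,0)\in B\}$. Start with the set $U$ of sites within distance $20$ of $B\cup(F\times\{0\})$, and with $D=B$. As long as there is a $v\in\T$ with
\[
\mathcal V(v)\not\subset U\quad\text{and}\quad\PP_U(v\text{ is bad})>\delta,
\]
take the first such $v$ in some fixed order, add it to $D$, and add $\mathcal V(v)$ to $U$. From now on $U$ and $D$ denote the final sets, and $b=|D|$. If $|B|>k$, put $U=\emptyset$ and $D=B$. All sites of $D$ are dangerous, so \eqref{danger} and \eqref{LW} give
\begin{equation}\label{sizes}
\PP(b>k)\le e^{-ck\log^3k},\qquad |F|\le Lb\ \text{ and }\ |U|\le CLb\ \text{ if }b\le k .
\end{equation}

Let $\mathcal G$ be the $\sigma$-field generated by $B$, $U$ and $(X_v)_{v\in U}$. The set $D$ is $\mathcal G$-measurable. Until the end of this subsection we work on the event $\{b\le k\}$. Call $v\in\T$ \emph{active} if $\mathcal V(v)\not\subset U$. For a given value of $B$, the above procedure reads only variables in $U$. Consequently, the conditional law of the noise given $\mathcal G$ is $\PP_U$ conditioned on all active sites being good. By construction, each active site is bad with $\PP_U$-probability at most $\delta$.

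Let $N^-$ be the number of vertices in one period that lie in finite clusters of diameter at least $\ell$ and sign $-1$. By \eqref{Gamma}, all finite clusters of diameter at least $\ell$ lie in the blocks of $F$. Hence $\sigma=\sigma^0$ outside these blocks. By Lemma \ref{local}, $\mathcal G$ determines $\omega$ and the signs on the blocks within distance $2$ of $F$. It therefore determines every finite cluster that meets a block of $F$, and with them $\sigma$ on these blocks. Thus $N^-$ and $\Delta=\sum_x(\sigma_x-\sigma_x^0)$ are $\mathcal G$-measurable, and by \eqref{sigma0},
\begin{equation}\label{Delta}
\Delta=-2N^-+O(\ell^db).
\end{equation}
Put
\[
\xi_u=\sum_{x\in Q_u}\sigma^0_x-\E\Big(\sum_{x\in Q_u}\sigma_x^0\,\Big|\,B=\emptyset\Big),\qquad \xi_F=\sum_{u\in F}\xi_u ,
\]
so that $M=\E(M\mid B=\emptyset)+\Delta+\sum_u\xi_u$.

\begin{lemma}\label{cond}
There is an $h_0=c\ell^{-d}$ such that $\E(e^{hM}\mid\mathcal G)$ and $\E(e^{hM}\mid B=\emptyset)$ have no zeros in $|h|\le h_0$. For $|h|\le h_0/2$, the function
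\[
\Phi(h)=\log\E(e^{hM}\mid\mathcal G)-\log\E(e^{hM}\mid B=\emptyset),\qquad\Phi(0)=0,
\]
satisfies
\begin{equation}\label{Phi}
|\Phi(h)+2hN^-|\le|h|\,|\xi_F|+C\ell^db\,|h|+C\ell^{2d}Lb\,|h|^2 .
\end{equation}
Moreover, $[h^k]\log\E(e^{hM}\mid B=\emptyset)=O((\log k)^{Ck})$.
\end{lemma}

\begin{proof}
Let $\mathbf h=(h_u)$ be complex numbers with $|h_u|\le h_0$. Put $g_v=\mathbf 1\{v\text{ good}\}e^{h_u\xi_u}-1$ if $v=(u,0)$, and $g_v=\mathbf 1\{v\text{ good}\}-1$ for the other sites. Consider
\[
Z_U(\mathbf h)=\E_U\prod_{v\text{ active}}(1+g_v).
\]
Join sites at distance at most $8$. Expanding the product exhibits $Z_U$ as the partition function of a gas of mutually non-adjacent connected sets $P$ of active sites, with weights $\E_U\prod_{v\in P}g_v$. The sites can be divided into a bounded number $s$ of classes, in each of which the $g_v$ are independent. By H\"older's inequality, the weight of $P$ has modulus at most $(Ch_0\ell^d+\delta^{1/s})^{|P|}$.

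If $\delta$ and $h_0\ell^d$ are small enough, the theorem of Koteck\'y and Preiss \cite{KP} applies. It shows that $Z_U\ne0$ and that $\log Z_U=\sum_Pa_U(P)$, the sum being over connected sets. Here $a_U(P)$ is a holomorphic function of the weights of the subsets of $P$, and
\begin{equation}\label{KPbound}
\sum_{P\ni v}|a_U(P)|\,e^{\diam P}\le1\quad\text{for every }v.
\end{equation}
The same holds for $Z_\emptyset$, and $a_U(P)=a_\emptyset(P)$ if $\dist(P,U)>4$.

Take all $h_u$ equal to $h$. Up to a linear function of $h$, $\log\E(e^{hM}\mid\mathcal G)$ equals $\log Z_U(h)-\log Z_U(0)$, and similarly for $B=\emptyset$. This proves the first assertion. The last one follows from $|\log Z_\emptyset|\le|\T|$ and Cauchy's inequality. Since $|\log Z_U-\log Z_\emptyset|\le C|U|$, we also obtain
\[
|\Phi(h)-h\Phi'(0)|\le C|U|\,|h|^2h_0^{-2}\le C\ell^{2d}Lb\,|h|^2 .
\]
It remains to estimate
\[
\Phi'(0)=\Delta+\xi_F+\sum_{u\notin F}\E(\xi_u\mid\mathcal G).
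\]
If $(u,0)$ is active, then $\E(\xi_u\mid\mathcal G)$ is the derivative of $\log Z_U-\log Z_\emptyset$ with respect to $h_u$ at $\mathbf h=0$. Only those $P$ which contain $(u,0)$ and come within distance $4$ of $U$ contribute. Thus \eqref{KPbound} and Cauchy's inequality give
\[
|\E(\xi_u\mid\mathcal G)|\le C\ell^de^{-\dist((u,0),U)} .
\]
For inactive sites this bound is trivial. Every point of $F$ with a neighbour outside $F$ is bad, so for $u\notin F$ we have $\dist((u,0),U)\ge\dist((u,0),D)-20$. The sum over $u\notin F$ is therefore $O(\ell^db)$, and \eqref{Phi} follows from \eqref{Delta}.
\end{proof}

\subsection{Proof of \eqref{rep} and of property (i)}
On $\{b\le k\}$ we define
\[
Y=2N^-L^{-d},\qquad \varepsilon(z)=\Phi(-z/L)-kzY,\qquad\mathcal E=\{b\ge1\}.
\]
Both $Y$ and $\varepsilon$ vanish outside $\mathcal E$, and $\varepsilon$ is real on the real axis. Since $L^{d-1}=k$, it follows from \eqref{Phi} that, for large $k$,
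\[
L^{1/4}\|\varepsilon\|\le L^{-2/3}|\xi_F|+b .
\]
The $\xi_u$ have a finite range of dependence and are bounded by $2\ell^d$, and $|\E\xi_u|\le n^{-d}$ by \eqref{manybad}. The inequalities of H\"older and Hoeffding give, for every deterministic set $F'$ and real $t$,
\begin{equation}\label{hoeff}
\E e^{t\xi_{F'}}\le\exp\big(|t|+Ct^2\ell^{2d}|F'|\big).
\end{equation}
If $|t|=2L^{-2/3}$ and $|F'|\le Lj$ with $j\ge1$, the right-hand side is at most $e^j$.

There are at most $(2|\T|)^j$ values of the pair $(D,B)$ with $|D|=j$, and $B$ determines $F$. We sum over these values and use the Cauchy--Schwarz inequality, \eqref{danger} and \eqref{hoeff}. The result is
\begin{equation}\label{expmom}
\E\big(e^{L^{1/4}\|\varepsilon\|};\,1\le b\le k\big)\le\sum_{j\ge1}\big(C|\T|e^{-c\log^3k}\big)^j\le e^{-c\log^3k}.
\end{equation}
Let $\Omega=\{b\le k,\ \|\varepsilon\|\le kL^{-1/8}\}$. This event belongs to $\mathcal G$, and by \eqref{sizes} and \eqref{expmom},
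\begin{equation}\label{Omega}
\PP(\Omega^c)\le e^{-ck\log^3k}.
\end{equation}

The probability measure in Theorem \ref{thm1} is $\PP(\,\cdot\mid\Omega)$. Property (i) follows from \eqref{expmom}. Since $|M|\le n^d$, conditioning on $\Omega$ changes $\kappa_k(M)$ by at most $e^{Ck\log k}\PP(\Omega^c)=o(1)$. Finally, we have the exact identity
\[
\E(e^{hM}\mid\Omega)=\E(e^{hM}\mid B=\emptyset)\,\E\big(e^{kzY+\varepsilon(z)}\mid\Omega\big),\qquad z=-Lh.
\]
We take logarithms and extract the coefficient of $h^k$. By \eqref{cum} and the last assertion of Lemma \ref{cond}, this gives \eqref{rep}.

\section{Bounds for the kernel}\label{s3}

In this section we prove properties (ii) and (iii). The upper bounds are first derived for the measure $\phi$ and then transferred to the periodic model.

\subsection{Large finite clusters}
Fix a cube of side $n$ in $\Z^d$. Call a finite cluster \emph{large} if it is contained in this cube and has diameter at least $\ell$. Let $N$ be the total size of the large clusters. For a single cluster, estimates of the following kind are in Cerf's book \cite{Cerf}. We need them for all large clusters together.

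\begin{lemma}\label{tail}
For all $V\ge0$ we have $\phi(N\ge m^*V)\le C\exp(-cV^{\frac{d-1}d})$. Moreover, as $k\to\infty$, uniformly for $V\ge k$,
\begin{equation}\label{sharp}
\phi(N\ge m^*V)\le\exp\big(-(w-o(1))V^{\frac{d-1}d}\big).
\end{equation}
\end{lemma}

\begin{proof}
In this proof the blocks have a large fixed side $\ell_0$, and $\Gamma(\mathcal C)$ refers to these blocks. By (A) and (B), any $j$ given blocks are all irregular with probability at most $\delta_0^j$, where $\delta_0\to0$ as $\ell_0\to\infty$.

Let $G=\sum|\Gamma(\mathcal C)|$, the sum being over the large clusters. A block meets at most $\ell_0^d$ clusters, so the union of the $\Gamma(\mathcal C)$ has at least $G\ell_0^{-d}$ elements. If it has $j$ elements, then by \eqref{Gamma} it has at most $j\ell_0/\ell$ $*$-components. Since $\log n=o(\ell)$, for large $k$ there are at most $C_d^j$ such sets, with $C_d$ depending only on $d$. For a suitable $\ell_0$ we conclude, using also \eqref{LW}, that
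\begin{equation}\label{G}
\phi(G\ge g)\le Ce^{-cg},\qquad \sum_{\mathcal C\text{ large}}|\mathcal C|^{\frac{d-1}d}\le CG .
\end{equation}
This gives the first assertion.

Put $\lambda=V^{1/d}$, and note that $\ell$ and $\log n$ are $o(\lambda)$. By \eqref{G}, in proving \eqref{sharp} we may restrict ourselves to the event $G\le C_1\lambda^{d-1}$, where $C_1$ depends only on $d$ and $\beta$.

\emph{Step 1: clusters of diameter $O(\lambda)$.} Fix a large $a$, and let $N_a$ be the total size of the large clusters of diameter at most $a\lambda$. We show that
\begin{equation}\label{step1}
\phi\big(N_a\ge(1-o(1))m^*V\big)\le\exp\big(-(w-o(1))\lambda^{d-1}\big).
\end{equation}
Again we may assume that $G\le C_1\lambda^{d-1}$. Fix a small $\eta>0$. By \eqref{G}, the large clusters of size less than $\eta V$ have total size at most $C\eta^{1/d}V$, and the number of the others is at most some $J=J(\eta)$.

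Surround each of the latter that is counted in $N_a$ by a cube $x_i+\Lambda_r$ centred at one of its vertices, with $r=\lceil2a\lambda\rceil$. Whenever two of the cubes $x_i+\Lambda_{2r}$ intersect, discard one of them and multiply $r$ by $5$. After at most $J$ steps the doubled cubes are disjoint, and the clusters still lie in the interiors of the cubes $x_i+\Lambda_r$.

Let $E_i$ be the event that the clusters of size at least $\eta V$ in the interior of $x_i+\Lambda_r$ have total size at least $m^*v_iV$. Our event is covered by $O(n^{dJ})$ events $\bigcap_iE_i$, in which the $v_i\in(0,1]$ are multiples of $\eta/J$ with $\sum v_i\ge1-C\eta^{1/d}$. By (A),
\[
\phi\Big(\bigcap_iE_i\Big)\le(1+o(1))\prod_i\phi^1_{x_i+\Lambda_{2r}}(E_i).
\]

Consider one factor, and write $\Lambda=x_i+\Lambda_{2r}$. Let $T$ be the number of vertices of $\Lambda$ whose cluster touches the boundary or has size at least $\eta V$. For every fixed $\eta'>0$,
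\[
\phi^1_\Lambda\big(T>m^*|\Lambda|+\eta'V\big)\le e^{-cV}.
\]
To see this, divide $\Lambda$, up to a negligible boundary layer, into cubes of a large fixed side. A vertex counted in $T$ is joined to the boundary of its own cube. The numbers of vertices with this property are dominated by independent copies under the wired measures of the cubes. Their mean density tends to $m^*$ as the side grows, and $|\Lambda|=O(V)$, so Hoeffding's inequality applies.

Suppose that $E_i$ occurs and $T\le m^*|\Lambda|+\eta'V$, and colour the clusters. With probability bounded below, the boundedly many clusters in the definition of $E_i$ all get the sign $-1$, and the other clusters not touching the boundary have total spin at most $0$. In that case $\sum_\Lambda\sigma_x\le m^*|\Lambda|+\eta'V-2m^*v_iV$. Since $a$ is large, (C) applies. Letting $\eta'\to0$, we find
\[
\phi^1_\Lambda(E_i)\le\exp\big(-(wv_i^{\frac{d-1}d}-o(1))\lambda^{d-1}\big).
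\]
As $\sum v_i^{(d-1)/d}\ge(\sum v_i)^{(d-1)/d}$ and $\eta$ is arbitrary, \eqref{step1} follows.

\emph{Step 2: cutting long clusters.} Let $H$ be the set of vertices in the blocks of $\bigcup\overline{\Gamma(\mathcal C)}$. It contains all large clusters. We have $|H|\le CV$, and the edge boundary $\partial H$ has at most $C\lambda^{d-1}$ elements. The constants in this step do not depend on $a$.

Consider the grid of vertices having some coordinate congruent to $s$ modulo $\lfloor a\lambda\rfloor$. By averaging over $s$, we can choose it so that
\begin{itemize}
\item the intersection $S$ of $H$ with the grid has at most $C\lambda^{d-1}/a$ vertices;
\item at most $C\lambda^{d-2}$ edges of $\partial H$ touch the grid;
\item at most $C\ell\lambda^{d-1}=o(V)$ vertices of $H$ are within distance $\ell$ of the grid.
\end{itemize}
A finite subset of a hyperplane is determined by its edge boundary in that hyperplane. The number of possible sets $S$ is therefore at most $n^{C\lambda^{d-2}}=\exp(o(\lambda^{d-1}))$.

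Close all edges incident with $S$. The large clusters break into pieces of diameter at most $a\lambda$. Each of their vertices farther than $\ell$ from the grid still lies in a piece of diameter at least $\ell$. So if $N\ge m^*V$, the new configuration has $N_a\ge(1-o(1))m^*V$. For a given $S$, by the finite energy property, the operation reduces probabilities by a factor of at most $e^{C|S|}$. Hence \eqref{step1} gives
\[
\phi(N\ge m^*V)\le\exp\big(-(w-C/a-o(1))\lambda^{d-1}\big),
\]
and we let $a\to\infty$.
\end{proof}

\subsection{The upper bounds}
Suppose that $|B|\le k$ in the periodic model. Then there is a period cube, made of blocks, whose boundary is at a distance of at least $100$ blocks from the spatial projection of $B$, and hence also from $F$. There are at most $n^d$ choices for this cube.

For each choice, couple the periodic model with the model on $\Z^d$ so that their noises agree over the cube. By Lemma \ref{local}, the two configurations $\omega$ agree on the blocks within distance $2$ of $F$. The clusters counted in $N^-$ are then large clusters of the model on $\Z^d$. Consequently,
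\[
\PP(N^-\ge m^*V\mid\Omega)\le2n^d\phi(N\ge m^*V).
\]
For $V=yL^d/(2m^*)$, the event on the left is $\{Y\ge y\}$, and $wV^{(d-1)/d}=kI(y)$. Thus Lemma \ref{tail} gives (ii) and the upper bound in (iii).

\subsection{The lower bound}
Fix $y>y_0$ and a small $v>0$. Let $\Lambda$ be a cube made of blocks, with $2m^*v|\Lambda|=(y+o(1))L^d$. The event
\[
E=\Big\{\sum_{x\in\Lambda}\sigma_x\le m^*(1-2v)|\Lambda|\Big\}
\]
is decreasing. By the FKG inequality and (C), its probability in the plus state is at least $e^{-kI(y)-o(k)}$. The field $\sigma^{(k^3)}$ on $\Lambda$ has the same law in both models. By \eqref{approx} and \eqref{manybad}, the same lower bound therefore holds in the periodic model.

Recall that $\E\sigma_x^0=m^*+o(1)$. By \eqref{hoeff}, for every fixed $\eta'>0$ we have $\sum_\Lambda\sigma^0_x\ge m^*|\Lambda|-\eta'L^d$, except with probability at most $\exp(-cL^d\ell^{-d})$. This exception and $\Omega^c$ are both negligible compared with $E$. On the rest of $E$, \eqref{sigma0} gives
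\[
2N^-\ge(y-\eta'-o(1))L^d-Ck\ell^d .
\]
If $\eta'<y-y_0$, this implies $Y\ge y_0$ for large $k$. Since $y$ can be taken arbitrarily close to $y_0$, the lower bound in (iii) follows. The proof of Theorem \ref{thm1} is complete.

\section{Asymptotics for the late coefficients}\label{s4}

We now prove Theorem \ref{thm2}. The function $y\mapsto ey\,e^{-I(y)}$ attains its maximum where $I(y)=d/(d-1)$, that is, at $y=A$. The maximum is
\[
\mu=Ae^{-\frac1{d-1}} .
\]
By Stirling's formula, $(L\mu)^k=A^kk!^{1/(d-1)}e^{o(k)}$, and the error term in \eqref{rep} is negligible in comparison. It is therefore enough to show that
\begin{equation}\label{goal}
[z^k]\log\E\big(e^{kzY+\varepsilon(z)}\big)=\mu^ke^{o(k)},
\end{equation}
where the $o(k)$ is real.

Fix $R$ with $2e/R<\mu$, so that $2/R<A$. Then fix $\theta\in(0,2/R)$ such that $2Ry\le\frac c2I(y)$ for $0\le y\le\theta$, where $c$ is the constant in (ii).

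\subsection{Small droplets}
Put $P(z)=\E(e^{kzY+\varepsilon(z)};Y\le\theta)$. By (ii), $\E(e^{2kRY};Y\le\theta)\le k^C$. By (i) and the Cauchy--Schwarz inequality, for $|z|\le R$,
\[
|P(z)-1|\le\PP(\mathcal E)+\E(e^{2kRY};Y\le\theta)^{1/2}\,\E(e^{2\|\varepsilon\|};\mathcal E)^{1/2}=o(1).
\]
Hence $|[z^k]\log P(z)|\le R^{-k}$, which is exponentially smaller than $\mu^k$. The function $\tilde\varepsilon=\varepsilon-\log P$ is real on the real axis and is uniformly $o(k)$ in $|z|\le R$. Near $z=0$,
\begin{equation}\label{series}
\log\E\big(e^{kzY+\varepsilon(z)}\big)=\log P(z)+\sum_{j\ge1}\frac{(-1)^{j-1}}jH(z)^j,\qquad H(z)=\E\big(e^{kzY+\tilde\varepsilon(z)};Y>\theta\big).
\end{equation}
The series converges there because $H(0)=o(1)$.

\subsection{Several droplets}
We write $H^j$ as an expectation over $j$ independent copies $(Y_i,\tilde\varepsilon_i)$, and put $y=Y_1+\dots+Y_j$. Cauchy's inequality on the circle of radius $1/\max(y,2/R)$ gives
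\begin{equation}\label{cauchy}
\Big|[z^k]\exp\Big(kzy+\sum_i\tilde\varepsilon_i(z)\Big)\Big|\le\big(e\max(y,2/R)\big)^ke^{j\,o(k)},
\end{equation}
where the $o(k)$ does not depend on $j$. The expression $I(y_1)+I(y_2)-I(y_1+y_2)$ increases in both variables. So, when all $Y_i>\theta$,
\[
\sum_iI(Y_i)\ge I(y)+(j-1)\gamma,\qquad\gamma=2I(\theta)-I(2\theta)>0 .
\]
For small $\eta>0$, let
\[
\mu_\eta=\sup_{y\ge0}\,e\max(y,2/R)\,e^{-(1-\eta)I(y)},
\]
which tends to $\mu$ as $\eta\to0$. By (iii) with $\eta/2$ in place of $\eta$, the quantity $\E(e^{(1-\eta)kI(Y)};Y>\theta)$ is bounded as $k\to\infty$. It follows that
\begin{equation}\label{Hj}
\big|[z^k]H(z)^j\big|\le\mu_\eta^k\exp\big(-(1-\eta)(j-1)\gamma k+j\,o(k)\big).
\end{equation}
If $\eta$ is small enough, the terms of \eqref{series} with $j\ge2$ thus contribute $O(\mu^ke^{-\gamma k/2})$. For $j=1$, since $\eta$ is arbitrary, \eqref{Hj} gives $|[z^k]H(z)|\le\mu^ke^{o(k)}$.

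\subsection{One droplet}
It remains to bound $[z^k]H(z)$ from below, and here positivity is used. By \eqref{cauchy}, the event $\theta<Y<2/R$ contributes at most $(2e/R)^ke^{o(k)}$ in modulus, which is exponentially smaller than $\mu^k$.

If $Y\ge2/R$, we apply Lemma \ref{saddle} of Appendix \ref{appB} in the variable $\zeta=Yz$. It shows that $[z^k]e^{kzY+\tilde\varepsilon(z)}$ is positive and equal to $(eY)^ke^{o(k)}$, uniformly. The contribution of this event is therefore a moment of a positive measure, and the lower bound in (iii) gives
\[
e^{o(k)}\,\E\big((eY)^k;Y\ge2/R\big)\ge e^{o(k)}(eA)^k\,\PP(Y\ge A)\ge\mu^ke^{o(k)} .
\]
This proves \eqref{goal}, and with it \eqref{main} and the assertion about the signs. An analytic continuation of $f$ from $h>0$ to a neighbourhood of the origin would have the Taylor coefficients $f_k$, and this is impossible since $A>0$. Theorem \ref{thm2} is proved.

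\section{Discussion}\label{s5}

We have determined the sign, the factorial order and the exponential rate of the late coefficients on the whole coexistence line $\beta>\beta_c$. We have not determined the factor $e^{o(k)}$. The calculations of \cite{Langer,GNW} also predict subleading factors, which come from the fluctuations of the surface of the critical droplet. To confirm them one would need sharp asymptotics in place of (C), and a finer description of $\varepsilon(z)$.

Our estimates are not uniform as $\beta\downarrow\beta_c$, so they do not yet give the corresponding statement in the scaling limit. It would also be interesting to have a representation of the remainders of the series $\sum f_kh^k$ for complex $h$, comparable to those of \cite{Nemes}, and to know whether $f$ continues analytically around the origin up to the negative real axis.

\appendix

\section{Proof of the estimate \eqref{bad}}\label{appA}

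We follow the argument of \cite{MO,HS}. Let $\psi(r)$ be the maximum, over the edges $e$ at the origin, of the probability that the upper and lower dynamics in $\Lambda_r$, started at time $-r$, disagree on $e$ at time $0$. This is a non-increasing function of $r$. By (A),
\[
\phi^1_{\Lambda_s}(e\text{ open})-\phi^0_{\Lambda_s}(e\text{ open})\le Ce^{-cs}.
\]
The dynamics in a fixed box converges to its stationary law, so $\psi(r)\to0$. We claim that
\begin{equation}\label{rec}
\psi(2r)\le Cs^d\psi(r)^2+Ce^{-cs}\qquad(1\le s\le r).
\end{equation}

Run the two dynamics in $\Lambda_{2r}$ from time $-2r$. They disagree somewhere in $\Lambda_s$ at time $-r$ with probability at most $Cs^d\psi(r)$. Whatever their states at that time, a disagreement on $e$ at time $0$ requires one between the upper and lower dynamics in $\Lambda_r$ started at time $-r$. The latter event is independent of the past. This accounts for the first term in \eqref{rec}.

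For the second term, run a stationary wired dynamics in $\Lambda_{2r}$ with the same noise, and let $\zeta$ be its restriction to $\Lambda_s$ at time $-r$. The law of $\zeta$ lies stochastically between $\phi^0_{\Lambda_s}$ and $\phi^1_{\Lambda_s}$. Hence the wired and free dynamics in $\Lambda_s$, started from $\zeta$ at time $-r$, are ordered and disagree on $e$ at time $0$ with probability at most $Ce^{-cs}$. If the two original dynamics agree on $\Lambda_s$ at time $-r$, then they equal $\zeta$ there, and afterwards they lie between these two. This proves \eqref{rec}.

Let $a_0$ be large, and suppose that $\psi(r)\le e^{-a}$ with $a_0\le a\le\sqrt r$. Taking $s=\lceil2a/c\rceil$ in \eqref{rec} gives $\psi(2r)\le Ca^de^{-2a}\le e^{-\sqrt2a}$. By iteration and monotonicity, $\psi(r)\le Ce^{-c\sqrt r}$.

Each edge is updated once in each unit time interval, so agreement at the integer times implies agreement at all intermediate times. The agreement required of a good site $(u,j)$ thus fails with probability at most $C\ell^{d+1}\psi(\ell)$. When it holds, the common configuration on $Q'_u$ is $\omega(t)$. Conditionally on the update times, $\omega(t)$ has law $\phi$ at the start of the interval and after each of the $O(\ell^{d+1})$ updates in $Q_u'$. By (B), regularity fails at one of these times with probability at most $C\ell^{d+1}e^{-c\ell}$. This proves \eqref{bad}.

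\section{An auxiliary saddle point estimate}\label{appB}

\begin{lemma}\label{saddle}
Let $\varepsilon_k(\zeta)$ be holomorphic for $|\zeta|\le2$, real for real $\zeta$, and uniformly $o(k)$. Then, for large $k$, the number $[\zeta^k]e^{k\zeta+\varepsilon_k(\zeta)}$ is positive and equal to $e^{k+o(k)}$. The estimate depends only on the bound for $\varepsilon_k$.
\end{lemma}

\begin{proof}
Put $g(\zeta)=\zeta+\varepsilon_k(\zeta)/k$. By Cauchy's inequalities, $g(\zeta)-\zeta$ and its first three derivatives are $o(1)$ for $|\zeta|\le3/2$. Hence there is a real $r=1+o(1)$ with $rg'(r)=1$. With $\chi(t)=g(re^{it})-g(r)-it$, we have
\[
[\zeta^k]e^{kg(\zeta)}=\frac{r^{-k}e^{kg(r)}}{2\pi}\int_{-\pi}^{\pi}e^{k\chi(t)}\,dt .
\]
Here $\chi(0)=\chi'(0)=0$, $\chi''(0)=-1+o(1)$, and $\chi'''$ is bounded. Moreover, $\operatorname{Re}\chi$ is even, so
\[
\operatorname{Re}\chi(t)=r(\cos t-1)+o(1)\,t^2\le-ct^2\qquad(|t|\le\pi).
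\]
We substitute $t=s/\sqrt k$ and use dominated convergence. The integral, which is real, equals $(1+o(1))\sqrt{2\pi/k}$. Since $g(r)=1+o(1)$, the lemma follows.
\end{proof}

\end{document}
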